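\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\PP{\mathbf{P}}
\def\cM{\mathcal{M}}
\def\cF{\mathcal{F}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}
\title{Poincar\'e maps and Julia sets on smooth submanifolds
of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If an open subset of the Julia set of an endomorphism of $\PP^k$ lies in a
smooth submanifold of real dimension $k$, then the Julia set is fixed by an
antiholomorphic birational involution. The same holds for smooth real
hypersurfaces, unless an iterate of the map preserves a rational fibration.
For $k=2$ we describe all maps whose Julia set has an open subset in a smooth
real hypersurface.
\end{abstract}

A rational function whose Julia set lies on a smooth curve near one of its
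points has its whole Julia set on a circle, and so becomes real after a change
of coordinate. This was shown in \cite{ES} and \cite{BE}; Fatou \cite{F} had
treated Julia sets which are locally smooth curves. We prove counterparts of
this theorem in all dimensions.

Throughout, $f:\PP^k\to\PP^k$ is a holomorphic map of algebraic degree
$d\geq2$, and its Julia set $J$ is the support of its measure of maximal
entropy. A {\em piece} of $J$ is a non-empty relatively open subset, and
{\em smooth} means $C^\infty$. An antiholomorphic birational involution is an
involution $\sigma(x)=\overline{R(x)}$ with a birational map $R$. It
{\em fixes} $J$ if $\sigma(x)=x$ at every point of $J$ where $R$ is defined.
\vspace{.1in}

\noindent
{\bf Theorem 1.} {\em If a piece of $J$ lies in a smooth submanifold of real
dimension $k$, then $J$ is fixed by an antiholomorphic birational involution of
$\PP^k$ which commutes with $f$.}
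\vspace{.1in}

\noindent
{\bf Corollary.} {\em Suppose in addition that no non-empty algebraic set of
codimension at least $2$ is totally invariant under $f$. Then, in suitable
homogeneous coordinates, $f$ has real coefficients and $J\subset\PP^k(\R)$.}
\vspace{.1in}

The extra assumption cannot be dropped. The Julia set of
$(z_1^d,\ldots,z_k^d)$ is the unit torus, and the only involution which fixes
it is $(1/\overline{z_1},\ldots,1/\overline{z_k})$.

For $k\geq2$ there is room for manifolds of dimension between $k$ and $2k$. We
say that $f$ {\em preserves a fibration} if $\pi\circ f=g\circ\pi$, where $\pi$
is a dominant rational map from $\PP^k$ to a variety $Y$ with $0<\dim Y<k$, and
$g$ is a rational self-map of $Y$.
\vspace{.1in}

\noindent
{\bf Theorem 2.} {\em If a piece of $J$ lies in a smooth real hypersurface,
then the conclusion of Theorem 1 holds, or some iterate of $f$ preserves a
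fibration.}
\vspace{.1in}

In dimension two we obtain a necessary and sufficient condition.
\vspace{.1in}

\noindent
{\bf Theorem 3.} {\em Let $k=2$. A piece of $J$ lies in a smooth real
hypersurface if and only if at least one of the following holds.

{\rm (a)} $J$ is fixed by an antiholomorphic birational involution commuting
with $f$.

{\rm (b)} $\pi\circ f=g\circ\pi$, where $\pi$ is a non-constant rational
function on $\PP^2$, and $g$ is a rational function of one variable whose Julia
set lies on a circle.

{\rm (c)} In suitable coordinates $f=[x_0^d:P(x_1,x_2):Q(x_1,x_2)]$, where
$[P:Q]$ is a Latt\`es map of $\PP^1$.}
\vspace{.1in}

Examples for Theorem 1 are the symmetric powers of a rational function with
real Julia set, and all real endomorphisms close to
$(z_1^2-6,\ldots,z_k^2-6)$. Case (b) contains the skew products $(g(z),q(z,w))$
over a polynomial $g$ with real Julia set. The maps in (c) were studied by
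Berteloot and Loeb \cite{BL}, who characterized them among homogeneous
polynomial maps of $\C^2$ by a spherical piece in the boundary of the basin of
the origin. Dupont \cite{Du} studied their analogs in higher dimensions. These
are the closest earlier results known to us. In our theorems the map is
arbitrary, and $J$ may be a small subset of the manifold, for example a Cantor
set. For polynomial automorphisms of $\C^2$, smoothness of Julia sets is
investigated in \cite{BK,CD}.

Two questions are left open. For $k\geq3$ we do not decide which fibred maps
occur in Theorem 2. And while \cite{BE} needs only a tangent at every point of
the curve, we use higher derivatives, because the eigenvalues at a periodic
point can have different moduli.

As in \cite{BE}, we pass to a Poincar\'e map and compare it with its
reflection. The main step is Lemma 2, which says when a meromorphic function is
a rational function of the Poincar\'e map. Its proof combines Siegel's method
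of auxiliary polynomials \cite{S} with a count of inverse branches. In
dimension one, such a count was used to prove algebraicity of local symmetries
in \cite{DFG}; see also \cite{JX}.
\vspace{.1in}

We need the following known facts, for which we refer to \cite[Section 1]{DS}.
The last two originate in \cite{BD1,BD2}.

(D1) If $\omega$ is the Fubini--Study form, the forms $d^{-n}(f^n)^*\omega$
have uniformly convergent local potentials. Their limit $T$ satisfies
$f^*T=d\cdot T$, and lifts to $dd^cG$ on $\C^{k+1}\setminus\{0\}$, where $G$ is
continuous and $G(tx)=G(x)+\log|t|$. The set $J$ is the support of $\mu=T^k$
and is totally invariant. The measure $\mu$ does not charge local complex
analytic sets of positive codimension, so countably many such sets never cover
a piece of $J$.

(D2) The repelling periodic points which belong to $J$ are dense in $J$.

(D3) There is a totally invariant proper algebraic set $E$ such that, for
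$a\notin E$, the points of $f^{-n}(a)$ become equidistributed with respect to
$\mu$. Given $\epsilon>0$, every point outside some proper algebraic set is the
center of a ball on which $f^n$ has at least $(1-\epsilon)d^{kn}$ inverse
branches whose images have diameters tending uniformly to $0$ as $n\to\infty$.
We call these branches {\em good}.
\vspace{.1in}

Let $p\in J$ be a repelling periodic point. Passing to an iterate, which does
not change $J$, we assume that $f(p)=p$. Let $\lambda_1,\ldots,\lambda_k$ be
the eigenvalues at $p$, ordered by increasing modulus. We give $z_j$ and
$\overline{z_j}$ the weight $a_j=\log|\lambda_j|>0$, and call a polynomial
{\em isobaric} if all its monomials have the same weight. By the
Poincar\'e--Dulac theorem (see \cite{B}) there is a holomorphic map
$F:\C^k\to\PP^k$, biholomorphic near $0$, such that
$$F\circ\Lambda=f\circ F,\qquad F(0)=p.$$
Here $\Lambda$ is a triangular polynomial automorphism whose $j$-th component
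is isobaric of weight $a_j$. Thus $\Lambda$ commutes with the dilations
$\delta_t(z)=(e^{a_1t}z_1,\ldots,e^{a_kt}z_k)$, $t\in\R$. Composition with
$\Lambda$ acts on the isobaric polynomials of weight $s$ with eigenvalues of
modulus $e^s$.

Put $I=F^{-1}(J)$, so that $\Lambda(I)=I$. By (D3), the image of $F$ contains
$\PP^k\setminus E$. A {\em deck germ} is a germ $\tau$ of a biholomorphism, at
a point of $I$, such that $F\circ\tau=F$. Deck germs preserve $I$. For a
holomorphic map $\Phi$ we write $\Phi^\#(z)=\overline{\Phi(\overline z)}$.
\vspace{.1in}

\noindent
{\bf Lemma 1.} {\em If a neighborhood of $p$ in $J$ lies in a smooth
submanifold of dimension $m$, then $I$ lies in
$$M=\{z:P_1(z,\overline z)=\ldots=P_{2k-m}(z,\overline z)=0\},$$
where the $P_i$ are real-valued isobaric polynomials with independent
differentials at $0$. The set $M$ is a connected manifold invariant under the
$\delta_t$.}
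\vspace{.1in}

{\em Proof.} Let $\rho$ be a smooth real function vanishing on $I$ near $0$,
and $\rho_s$ the part of weight $s$ of its Taylor series. We show by induction
on $s$ that $\rho_s=0$ on $I$. Let $z\in I$. If the parts of smaller weight
vanish on $I$, then Taylor's formula gives
$$0=\rho(\Lambda^{-n}z)=\rho_s(\Lambda^{-n}z)+o(e^{-sn}),\qquad n\to\infty.$$
The sequence $e^{sn}\rho_s(\Lambda^{-n}z)$ is a finite sum
$\sum q_i(n)\zeta_i^n$ with polynomials $q_i$ and $|\zeta_i|=1$. As it tends to
$0$, it vanishes identically. So $\rho_s(z)=0$.

Apply this to defining functions of the given submanifold. Among their
isobaric parts there are $2k-m$ with independent differentials at $0$. Their
common zero set is invariant under the $\delta_t$ and is a manifold near $0$,
so it is a connected manifold. This proves the Lemma.
\vspace{.1in}

Let $\cR$ be the ring of meromorphic functions $h$ in $\C^k$ such that for
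every $n\geq0$
$$h\circ\Lambda^n=u_n/v_n,\qquad v_n(0)=1,$$
with entire $u_n,v_n$ satisfying $\log(|u_n|+|v_n|)\leq C_Kd^n$ on each compact
set $K$. Let $\cK$ be its field of fractions. The ring $\cR$ contains the
polynomials. It is closed under differentiation, by Cauchy's estimates and
because $(D\Lambda^n)^{-1}$ is a polynomial matrix of size at most $e^{O(n)}$
on compact sets.

If $\Phi:\C^k\to\PP^l$ is holomorphic and $\Phi\circ\Lambda=g\circ\Phi$, where
$g$ is an endomorphism of degree $d$, then the affine coordinates of $\Phi$
centered at $\Phi(0)$ belong to $\cR$. To see this, choose lifts with
$\widehat\Phi(0)=(1,0,\ldots,0)=\widehat g(\widehat\Phi(0))$ and take for
$u_n,v_n$ components of $\widehat g^{\,n}\circ\widehat\Phi$. In particular,
$\cR$ contains the affine coordinates $F_1,\ldots,F_k$ of $F$.
\vspace{.1in}

\noindent
{\bf Lemma 2.} {\em If $h\in\cK$ and $h\circ\tau=h$ for every deck germ $\tau$,
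then $h=R\circ F$ with a rational function $R$.}
\vspace{.1in}

{\em Proof.} Take balls $U'\Subset U$ centered at $0$ such that
$(F_1,\ldots,F_k)$ is holomorphic and injective near $\overline U$. Write
$F_U=F|_U$ and $h_0=h\circ F_U^{-1}$. Fix $\epsilon>0$ with
$3\epsilon<\mu(F(U'))$. By (D1) we can choose $a\in J\setminus E$ and a ball
$W\subset F(U)$ centered at $a$, as in (D3), on which $h_0$ is holomorphic. For
large $n$, at least $2\epsilon d^{kn}$ good branches map $W$ into $F(U')$, and
their images are disjoint.

If an inverse branch $\gamma$ of $f^n$ maps $W$ into $F(U)$, then
$\Lambda^n\circ F_U^{-1}\circ\gamma\circ F$ is a deck germ at $F_U^{-1}(a)$.
Hence
\begin{equation}\label{copy}
h\circ\Lambda^n=h_0\circ f^n\circ F\quad\mbox{on}\quad F_U^{-1}(\gamma(W)).
\end{equation}

We first show that $h$ is algebraic over $\C(F_1,\ldots,F_k)$. Suppose that it
is not. Counting coefficients, we find for every large $N$ a polynomial $P$ of
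degree at most $N$ in $k+1$ variables such that $H=P(F_1,\ldots,F_k,h)$ is not
identically zero and vanishes at $F_U^{-1}(a)$ to an order
\begin{equation}\label{order}
q\geq cN^{1+1/k}.
\end{equation}
In this proof $c$ and $C$ denote positive constants independent of $N$ and $n$,
while $O(1)$ may depend on $P$.

Write $h=\alpha/\beta$ with $\alpha,\beta\in\cR$, and let $v_n$ be common
denominators for $F_1,\ldots,F_k,\alpha,\beta$ as in the definition of $\cR$.
The functions
$$u_n=v_n^{2N}\cdot(\beta^NH)\circ\Lambda^n$$
are entire, and $\log|u_n|\leq CNd^n+O(1)$ on $U$. The homogeneous part of
lowest degree of $u_n$ at $0$ is that of $\beta^NH$ composed with
$D\Lambda(0)^n$. This linear map is expanding for large $n$, so Cauchy's
estimate gives $\sup_{U'}\log|u_n|\geq-O(1)$. It follows that the
plurisubharmonic function $\log|u_n|$ has $L^1$ norm at most $CNd^n+O(1)$ on a
fixed neighborhood of $\overline{U'}$. By (D1) and the
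Chern--Levine--Nirenberg inequality,
\begin{equation}\label{upper}
\int_{U'}dd^c\log|u_n|\wedge(f^n\circ F)^*\omega^{k-1}
\leq d^{(k-1)n}\bigl(CNd^n+O(1)\bigr).
\end{equation}
On the other hand, by Lelong's inequality the zero divisor of
$H_0=H\circ F_U^{-1}$ has mass at least $cq$ in $W$. By (\ref{copy}), $u_n$ is
divisible by $H_0\circ f^n\circ F$ on each set
$F_U^{-1}(\gamma(W))\subset U'$. So the integral in (\ref{upper}) is at least
$2\epsilon d^{kn}cq$. Letting $n\to\infty$ we get $q\leq CN$, which contradicts
(\ref{order}) for large $N$.

Thus $P(F_1,\ldots,F_k,h)=0$ with an irreducible polynomial $P$. Let
$X\subset\C^k$ be the set where the leading coefficient and the discriminant of
$P$ with respect to the last variable do not vanish. Then
$$Y=\{(x,t)\in X\times\C:P(x,t)=0\}$$
is a connected smooth affine variety which covers $X$. It remains to show that
this covering has one sheet.

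Let $\Phi_n=(F,h)\circ\Lambda^n$. It maps the open set $(f^n\circ F)^{-1}(X)$
holomorphically to $Y$. Take a smooth function $\chi$ with compact support in
$U$ such that $0\leq\chi\leq1$ and $\chi=1$ on $U'$, and put
$$\theta_n(y)=d^{-kn}\sum_{\Phi_n(z)=y}\chi(z),\qquad y\in Y.$$
Then $0\leq\theta_n\leq1$. For a test form $\eta$ of bidegree $(k-1,k-1)$ on
$Y$, we have by (D1)
\begin{align*}
\Bigl|\int_Y\theta_n\,dd^c\eta\Bigr|
&=d^{-kn}\Bigl|\int dd^c\chi\wedge\Phi_n^*\eta\Bigr|\\
&\leq C_\eta\,d^{-kn}\int_{\operatorname{supp}\chi}
dd^c|z|^2\wedge(f^n\circ F)^*\omega^{k-1}=O(d^{-n}).
\end{align*}
So every weak limit of $\theta_n$ is a bounded pluriharmonic function on $Y$,
and hence a constant.

Now consider the part of $Y$ over $W\cap X$. For large $n$, a good branch whose
image meets $F(\operatorname{supp}\chi)$ maps $W$ into $F(U)$. By (\ref{copy})
it contributes to $\theta_n$ only on the graph of $h_0$. Therefore
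$\theta_n\geq2\epsilon$ on this graph, and $\theta_n\leq\epsilon$ on all other
sheets. So there are no other sheets, and the Lemma is proved.
\vspace{.1in}

We now choose the point $p$. From here on, $m<2k$ is the smallest dimension of
a smooth submanifold containing a piece of $J$. By (D2) and Lemma 1, some piece
lies in a real-analytic submanifold $M_0$ of dimension $m$. It has the
following uniqueness property.
\vspace{.05in}

(U) {\em A real-analytic function on a connected open subset of $M_0$ which
vanishes on a piece of $J$ vanishes identically.}
\vspace{.05in}

\noindent
Otherwise take a point of that piece where the order $q$ of vanishing is
smallest. A suitable derivative of order $q-1$ vanishes on the piece and has
non-zero differential at this point, contrary to the minimality of $m$.

A local parametrization of $M_0$ near a point of $J$ extends holomorphically to
an open subset of $\C^m$, and by (D1) the extension has rank $k$ somewhere.
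Thus $m\geq k$, and outside a nowhere dense analytic subset $M_0$ is
{\em generic}, which means that its tangent space spans $\C^k$ over $\C$.

We recall some notions for generic real-analytic manifolds from \cite{BER2}.
Locally such a manifold is given by
$\overline{z''}=\Theta(z,\overline{z'})$, where
$z=(z',z'')\in\C^{m-k}\times\C^{2k-m}$ and $\Theta$ is holomorphic. Its
complexification and its Segre varieties are
$$\cM=\{(z,w):w''=\Theta(z,w')\},\qquad Q_z=\{w:(z,w)\in\cM\}.$$
The {\em Segre map} sends $z$ to the Taylor coefficients of $\Theta(z,\cdot)$.
The {\em bracket rank} at a point is the dimension of the space spanned there
by the real vector fields in the complex tangent bundle and their iterated
commutators. The bracket rank and the rank of the Segre map do not depend on
the coordinates. Locally they are constant outside a nowhere dense analytic
subset.

By (U) and (D2) we can choose $p\in M_0$ such that $M_0$ is generic and these
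two ranks are constant near $p$. If $k=2$ and $m=3$, we also arrange that the
Levi form is either non-zero at $p$ or identically zero near $p$. Let $M$ be
given by Lemma 1 for this $p$. By (U), $M$ coincides with $F^{-1}(M_0)$ near
$0$. Again by (U), $\Lambda(M)=M$, and so (U) holds for $I\subset M$ at every
point of $I$. Consequently {\em every deck germ preserves $M$.}

Solving the equations $P_i(z,w)=0$ near $0$, we obtain a map $\Theta$ which is
equivariant under the dilations. So its components are isobaric polynomials,
and $\cM=\{P_1=\ldots=P_{2k-m}=0\}\subset\C^{2k}$ is the whole graph of
$\Theta$. The same applies with $z$ and $w$ interchanged. Thus both projections
$\cM\to\C^k$ are trivial bundles with fiber $\C^{m-k}$. The two ranks are
constant on $M$.
\vspace{.1in}

{\em Proof of Theorem 1.} Here $m=k$, so $\Theta$ is a polynomial map of
$\C^k$, invertible at $0$, with $\Theta(z)=\overline z$ on $M$. The identity
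$\Theta\circ\Lambda=\Lambda^\#\circ\Theta$ holds on $M$, hence everywhere. So
the map $\Phi=F^\#\circ\Theta$ satisfies
$$\Phi\circ\Lambda=f^\#\circ\Phi,\qquad
\Phi(z)=\overline{F(z)}\quad\mbox{for}\quad z\in I.$$
By the first equation, the affine coordinates of $\Phi$ are in $\cR$. By the
second, every deck germ satisfies $\Phi\circ\tau=\Phi$ on $I$, and thus
identically, in view of (D1). Lemma 2 gives $\Phi=R\circ F$ with a dominant
rational map $R$.

The map $\sigma=\overline R$ is the identity on a dense subset of $J$, so it
fixes $J$. As $J$ is Zariski dense, $\sigma\circ\sigma$ is the identity and
$\sigma\circ f=f\circ\sigma$. The last argument applies to the original map as
well as to its iterate. This completes the proof of Theorem 1.
\vspace{.1in}

{\em Proof of the Corollary.} Represent $R$ by forms without common factor.
Their common zero set $Z$ has codimension at least $2$. The resulting forms for
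$R\circ f$ and $f^\#\circ R$ have common zero sets $f^{-1}(Z)$ and $Z$, so they
have no common factor either. As $R\circ f=f^\#\circ R$, we get $f^{-1}(Z)=Z$.
Hence $Z$ is empty and the birational map $R$ is linear. An antiholomorphic
projective involution with a fixed point is complex conjugation in suitable
coordinates, and the Corollary follows.
\vspace{.1in}

For Theorem 2 we need four more lemmas.
\vspace{.1in}

\noindent
{\bf Lemma 3.} {\em If $\tau$ is a rational map of $\C^k$ with $F\circ\tau=F$,
then its $j$-th component is a polynomial whose monomials have weight at most
$a_j$.}
\vspace{.1in}

{\em Proof.} Let $z(t)$ be a rational curve in $\C^k$, holomorphic for
$r_0\leq|t|<\infty$. Let $A(r)$ be the mass of $(F\circ z)^*T$ in $r_0<|t|<r$.
If $z(t)$ is bounded as $t\to\infty$, then so is $A(r)$. Otherwise put
$s=\max_j(\deg z_j)/a_j>0$, where $\deg$ denotes the order of the pole at
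$\infty$. We claim that
\begin{equation}\label{growth}
\lim_{r\to\infty}\frac{\log A(r)}{\log r}=s\log d.
\end{equation}

Let $n=n(r)\geq0$ be the smallest integer such that
$\varphi_r(t)=\Lambda^{-n}(z(rt))$ satisfies $|\varphi_r|\leq1$ on the unit
circle. The coefficients of $\delta_{n}\circ\Lambda^{-n}$ and of its inverse
grow at most polynomially in $n$, so $n\sim s\log r$. The maps $\varphi_r$ have
poles of bounded order at $\infty$ and tend to $0$ on the circles $|t|=r_0/r$.
By the maximum principle they form a normal family in $\C^*$, and every limit
$\varphi$ as $r\to\infty$ is a polynomial map. Mean values over circles show
that $\varphi(0)=0$, and minimality of $n$ shows that $\varphi\not\equiv0$. So
$F\circ\varphi$ is not constant.

The measure $(F\circ\varphi)^*T$ has positive mass in $\C^*$. Indeed, otherwise
$G$ would be harmonic along a lift of $F\circ\varphi$ to
$\C^{k+1}\setminus\{0\}$. After multiplying the lift by a zero-free entire
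function we would have $G=0$ along it, so it would be bounded and hence
constant. By normality and the continuity of $G$, there is thus $K>1$ such that
the mass of $(F\circ\varphi_r)^*T$ in $1/K<|t|<K$ lies between two positive
constants for all large $r$. Since $F(z(rt))=f^n(F(\varphi_r(t)))$, the
difference $A(Kr)-A(r/K)$ is comparable to $d^{n(r)}$. This gives
(\ref{growth}).

The curves $z(t)$ and $\tau(z(t))$ have the same function $A$. If $\tau$ had a
pole, we could choose the first bounded and the second unbounded, which is
impossible. So $\tau$ is a polynomial map, and it preserves the number $s$.
Take $z_i(t)=c_it^{n_i}$ with $n_i=\lfloor qa_i\rfloor$, large $q$, and generic
$c_i$. Then $s\leq q$, so every monomial $z^\gamma$ of $\tau_j$ satisfies
$\sum\gamma_in_i\leq qa_j$. We divide by $q$ and let $q\to\infty$. This proves
the Lemma.
\vspace{.1in}

Foliations below are holomorphic and may have singularities.
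\vspace{.1in}

\noindent
{\bf Lemma 4.} {\em If $k<m<2k$, then an iterate of $f$ preserves a foliation
of $\PP^k$ of dimension strictly between $0$ and $k$.}
\vspace{.1in}

{\em Proof.} It suffices to find polynomials $\phi_1,\ldots,\phi_l$ on $\C^k$,
where $0<l<k$, with independent differentials, such that the foliation by their
common level sets is invariant under $\Lambda$ and all deck germs. Indeed, write
$$d\phi_1\wedge\ldots\wedge d\phi_l=
\sum_{i_1<\ldots<i_l}h_{i_1\ldots i_l}\,dF_{i_1}\wedge\ldots\wedge dF_{i_l}.$$
The ratios of the coefficients belong to $\cK$ and are invariant under deck
germs. By Lemma 2 our foliation is the pullback by $F$ of a foliation $\cF$ of
$\PP^k$. Invariance under $\Lambda$ means that $f^*\cF=\cF$. We distinguish
three cases.

1. {\em The bracket rank $r$ is less than $m$.} Put $l=m-r$. As
$r\geq2(m-k)$, we have $0<l<k$. By the Frobenius theorem, the distribution
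spanned by the brackets has locally $l$ independent real-analytic first
integrals. They are CR functions, so they extend holomorphically. Conversely, a
holomorphic germ which is real on $M$ is a first integral. The isobaric parts
of such a germ at $0$ are again real on $M$. So there are isobaric polynomials
$\phi_1,\ldots,\phi_l$, real on $M$, whose differentials are independent at $0$
and therefore everywhere. If a local biholomorphism $\tau$ preserves $M$, then
the $\phi_i\circ\tau$ are real on $M$, so they are functions of
$\phi_1,\ldots,\phi_l$. This is the required invariance.

2. {\em The Segre map has rank $l<k$.} We have $l\geq2k-m>0$, and we take $l$
independent components of this polynomial map. If $\tau$ preserves $M$, then
$(\tau,\tau^\#)$ preserves $\cM$, so that
\begin{equation}\label{segre}
\tau^\#\ \mbox{maps an open part of}\ Q_z\ \mbox{onto an open part of}\
Q_{\tau(z)}.
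\end{equation}
A Segre variety is the graph of a polynomial map, and is determined by any open
part. So $\tau$ preserves the foliation by the fibers of the Segre map.

3. {\em The bracket rank is $m$ and the Segre map has rank $k$.} In the
terminology of \cite{BER2}, $M$ is then minimal and holomorphically
non-degenerate. Baouendi, Ebenfelt and Rothschild \cite{BER1} proved that a
local biholomorphism which maps an open part of a connected, generic, minimal
and holomorphically non-degenerate real algebraic manifold into that manifold
is algebraic. So every deck germ $\tau$ is algebraic. We show that it is
rational, using Segre varieties in the manner of Webster \cite{W}. Note that
the Segre map is injective near $0$, and hence on $\C^k$ because of the
dilations.

Let $\Delta\subset\C^k$ be an algebraic hypersurface outside which all branches
of $\tau$ are locally biholomorphic, and $\Delta^\#$ its complex conjugate. We
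claim that $Q_z\not\subset\Delta^\#$ for a general point $z$ of each component
$\Delta_1$ of $\Delta$. Otherwise the irreducible hypersurface
$\{z\in\Delta_1\}$ of $\cM$ would be a component of $\{w\in\Delta^\#\}$, and so
a union of fibers for each of the two projections. The vector fields tangent to
these fibers, and all their commutators, would be tangent to it. But they span
the tangent space of $\cM$ at $0$, since the bracket rank is $m$, and by
dilation they do so everywhere. This proves the claim.

Take such a point $z_1\in\Delta_1$ and $w_1\in Q_{z_1}\setminus\Delta^\#$. Every
branch of $\tau$ near $z_1$ can be reached by continuing $(\tau,\tau^\#)$ along
a path in $\cM$ which avoids $\{z\in\Delta\}\cup\{w\in\Delta^\#\}$ and ends near
$(z_1,w_1)$. The resulting branch of $\tau^\#$ is biholomorphic near $w_1$, and
(\ref{segre}) persists. It determines $Q_{\tau(z)}$, and hence $\tau(z)$, in
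terms of $z$. So $\tau$ does not branch around any component of $\Delta$, and
it is rational.

Let $l$ be the largest index with $a_l=a_1$. If $l=k$, then the $P_i$ are
linear, and the bracket rank is $2(m-k)<m$. So $l<k$. By Lemma 3, the first $l$
components of every deck germ are affine functions of $z_1,\ldots,z_l$. The
same is true for $\Lambda$, and we take $\phi_i=z_i$. This proves the Lemma.
\vspace{.1in}

For $k=2$ the next two lemmas are close to results of \cite{DJ,FP}.
\vspace{.1in}

\noindent
{\bf Lemma 5.} {\em Let $\cF$ be a foliation of $\PP^k$ of positive dimension
with $f^*\cF=\cF$. Then $\cF$ contains an invariant foliation of positive
dimension with algebraic leaves, or there is a holomorphic vector field
$v\not\equiv0$ on $\PP^k$, tangent to $\cF$, such that}
\begin{equation}\label{field}
Df\cdot v=\alpha\,v\circ f,\qquad\alpha\in\C^*.
\end{equation}

{\em Proof.} Let $\cS\subset T\PP^k$ be the tangent sheaf of $\cF$. It is
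saturated, hence reflexive. As $f$ is flat, $Df$ induces an injective map
$\cS\to f^*\cS$. If $\det\cS=\mathcal{O}(e)$, the determinant of this map is a
non-zero form of degree $(d-1)e$. So $e\geq0$.

Suppose that $e>0$. A foliation of a projective manifold whose canonical class
is not pseudo-effective contains a foliation of positive dimension with
algebraic leaves \cite{CP}. Among the subfoliations with algebraic leaves there
is a largest one \cite[Section 2]{LPT}. Its pullback by $f$ is again such a
subfoliation, of the same dimension, so the two coincide.

If $e=0$, then $\cS\to f^*\cS$ is an isomorphism outside a set of codimension
$2$, and hence everywhere. Consider the graded module
$\bigoplus_jH^0(\cS(j))$ over $\C[x_0,\ldots,x_k]$. By flatness and
reflexivity, substituting $f$ into its minimal free resolution gives the
minimal free resolution of the corresponding module for $f^*\cS$. This
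multiplies the degrees of all generators and relations by $d$. The two modules
are isomorphic, so all these degrees are $0$. Hence there are no relations, and
$\cS$ is a trivial bundle. So $Df$ induces a linear automorphism of $H^0(\cS)$,
and we take an eigenvector. This proves the Lemma.
\vspace{.1in}

\noindent
{\bf Lemma 6.} {\em If a holomorphic vector field $v\not\equiv0$ satisfies
{\rm(\ref{field})}, then $v=\sum b_jx_j\,\partial/\partial x_j$ in suitable
homogeneous coordinates. After passing to an iterate $f=[f_0:\ldots:f_k]$,
every monomial $x^\gamma$ of $f_j$ satisfies}
\begin{equation}\label{weights}
\sum_i\gamma_ib_i=d\,b_j.
\end{equation}

{\em Proof.} The field $v$ is given by a non-scalar matrix $A$. For a lift
$\widehat f$, equation (\ref{field}) reads
$$D\widehat f(x)Ax-\alpha A\widehat f(x)=\beta\widehat f(x)$$
with a constant $\beta$. So $\widehat f$ is an eigenvector of the linear
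operator on the left, and is annihilated by the nilpotent part of this
operator. If $N$ is the nilpotent part of $A$, this means that
$\widehat f(e^{tN}x)=e^{\alpha tN}\widehat f(x)$. Let $q$ be the degree of
$e^{tN}$ in $t$. For generic $x$ the left side grows like $|t|^{dq}$ and the
right side at most like $|t|^q$. So $N=0$, and we may take $A$ diagonal.

Now every monomial $x^\gamma$ of $f_j$ satisfies
$\ell(\sum\gamma_ib_i/d)=b_j$, where $\ell(t)=(dt-\beta)/\alpha$. Each $x_i^d$
occurs in some $f_j$, so $\ell$ permutes the set of the $b_j$. This set has at
least two elements, so $\ell$ has finite order. Replacing $f$ by $f^n$ replaces
$\ell$ by $\ell^n$, and the Lemma follows.
\vspace{.1in}

{\em Proof of Theorem 2.} If $m=k$, we apply Theorem 1. Otherwise $k\geq2$, and
Lemmas 4 and 5 apply to an iterate of $f$. An invariant foliation with
algebraic leaves is an invariant fibration. In the remaining case we have
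(\ref{weights}). Applying to it a suitable $\Q$-linear map $\C\to\Q$, we replace
the $b_j$ by integers, not all equal. For the action $t\cdot x=[t^{b_j}x_j]$ of
$\C^*$ we then have $f(t\cdot x)=t^d\cdot f(x)$. So $f$ preserves the fibration
by the orbits. This completes the proof of Theorem 2.
\vspace{.1in}

{\em Proof of Theorem 3.} We begin with sufficiency. In case (a), near a point
of $J$ where $\sigma$ is defined, its fixed set is a real-analytic surface. In
case (b), a repelling periodic point of $f$ at which $\pi$ is a submersion is
mapped to a repelling periodic point of $g$. By (D2), a piece of $J$ lies in
the smooth part of the preimage of the circle. In case (c), $J$ lies in the
zero set of the function $G$ of (D1) for the map $(P,Q)$ of $\C^2$. The measure
of maximal entropy of a Latt\`es map has a real-analytic density outside a
finite set, so this zero set is a real-analytic hypersurface outside finitely
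many lines; see \cite{BL}.

Conversely, if $m=2$ then (a) holds by Theorem 1. Let $m=3$. We work with
iterates of $f$, and return to the original map at the end of each case.

The foliation $\cF$ of Lemma 4 has algebraic leaves. Indeed, otherwise it is
generated by a field as in Lemma 6 with $b_1-b_0$ and $b_2-b_0$ linearly
independent over $\Q$. Then (\ref{weights}) gives $f_j=c_jx_j^d$, so $J$ is a
torus and $m=2$. By L\"uroth's theorem, the rational first integrals of $\cF$
thus form a field $\C(\pi)$. It is algebraically closed in $\C(\PP^2)$, so the
general fiber of $\pi$ is irreducible. We have $\pi\circ f=g\circ\pi$, and a
comparison of degrees gives $\deg g=d$. We examine the two possibilities for
the Levi form.

1. {\em $M$ is Levi-flat.} This is Case 1 of Lemma 4, and $M=\{\Im\phi=0\}$
with an isobaric polynomial $\phi$ such that $d\phi(0)\neq0$. We have
$\phi\circ\Lambda=\lambda\phi$ with real $\lambda$. The level sets of $\phi$
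are connected, so $\pi\circ F=\psi\circ\phi$, where $\psi$ is meromorphic in
$\C$ and $\psi(\lambda t)=g(\psi(t))$. The function $h=\psi^\#\circ\phi$
satisfies $h\circ\Lambda=g^\#\circ h$, and $h=\overline{\pi\circ F}$ on $I$. As
in the proof of Theorem 1, Lemma 2 gives $h=R\circ F$. Here $R$ is a first
integral of $\cF$, so $R=S\circ\pi$ with a rational function $S$. The map
$t\mapsto\overline{S(t)}$ fixes the infinite set of values of $\pi$ on $J$.
Therefore it is the reflection in a circle, and we may assume that $\pi$ is
real on $J$.

Now let $f$ be the original map. The function $\pi\circ f$ is also real on $J$.
If it were algebraically independent of $\pi$, we would have $m=2$. So
$\pi\circ f=g\circ\pi$ for the original map too, with a new $g$. By (D1) we can
choose $x\in J$, not on the forward orbit of an indeterminacy point of $\pi$,
such that $t=\pi(x)$ has an irreducible fiber and is not exceptional for $g$.
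If $g^n(t')=t$, then $f^n$ maps the closure of the fiber over $t'$ onto that
over $t$. So $t'=\pi(x')$ for some $x'\in f^{-n}(x)\subset J$. Thus the
backward orbit of $t$ lies in $\R\cup\{\infty\}$, and so does the Julia set of
$g$. This is (b).

2. {\em The Levi form is non-zero at $0$.} This is Case 3 of Lemma 4. We denote
the coordinates in $\C^2$ by $(z,w)$. As $P_1$ is isobaric, we have $a_2=2a_1$,
and after rescaling $w$ the equation of $M$ is
$$\Im w=|z|^2+\Re(cz^2).$$
By Lemma 3 the deck germs form a group $\Gamma$ of maps
$$\tau(z,w)=(uz+b,\ \kappa w+q(z)),\qquad\deg q\leq2.$$
Invariance of $M$ gives $\kappa=|u|^2$. If $|u|\neq1$, then $\tau$ or its
inverse has a globally attracting fixed point, and $F$ is constant. So
$|u|=\kappa=1$.

The pullback of $\cF$ is given by $z=\mbox{const}$. So $\pi\circ F=\psi(z)$,
where $\psi(\lambda_1z)=g(\psi(z))$. The function $\psi$ is invariant under the
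motions $z\mapsto uz+b$ coming from $\Gamma$, which therefore form a discrete
group. Suppose that this group does not contain two independent translations.
Then each of its orbits lies in a strip. Take $a\in J\setminus E$ which is not
a critical value of any iterate of $f$. Then $F^{-1}(a)$ is one orbit of
$\Gamma$. By (D3), each point of $I$ near $0$ is the limit of a sequence whose
$n$-th term lies in $\Lambda^{-n}(F^{-1}(a))$. So the $z$-coordinates of these
points of $I$ lie on one real line, contrary to (U). Hence $\psi$ is elliptic
and $g$ is a Latt\`es map. In particular, $g$ has no totally invariant finite
set.

The field $\partial/\partial w$ is invariant under $\Gamma$. Lemma 2, applied
to $\partial F_j/\partial w$, gives a rational vector field $v$ with
$v\circ F=\partial F/\partial w$. It satisfies (\ref{field}) and is holomorphic
in the image of $F$. So a polar curve $C$ of $v$ is a component of $E$, and
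after iteration we may assume that $f^{-1}(C)=C$. In suitable coordinates at a
general point of $C$ and at its image we have $C=\{x=0\}$ and
$f(x,y)=(x^d,y)$. By (\ref{field}), the order $\nu$ of $v$ along $C$ in the
frame $x\,\partial/\partial x$, $\partial/\partial y$ satisfies $\nu=d\nu$. So
$\nu=0$, and $v$ has no poles.

We apply Lemma 6. As the leaves are algebraic, we may rescale $v$ so that the
$b_j$ are integers. If $b_0<b_1<b_2$, then (\ref{weights}) gives $f_0=c_0x_0^d$
and $f_2=c_2x_2^d$. We can take $\pi=x_0^rx_2^s/x_1^{r+s}$ with positive
integers $r,s$, and then $g^{-1}(0)=\{0\}$, which is impossible. So two of the
$b_j$ coincide, say $b_1=b_2$. Now (\ref{weights}) says that our iterate has
the form (c).

Finally, let $f$ be the original map, and let $h=f^n$ have the form (c), where
we may take $n\geq2$. The line $L=\{x_0=0\}$ is the only curve totally
invariant under $h$, since other components would meet $L$ in a totally
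invariant finite set. So $f^{-1}(L)=L$, and $f$ is a polynomial map of $\C^2$.
Let $H_d$ be its homogeneous part of degree $d$, and suppose that it has a next
non-zero part $H_i$, $i<d$. Then $h\circ f$ has the non-zero homogeneous part
$Dh(H_d)H_i$ of degree $d^{n+1}-(d-i)$. This number is not divisible by $d^n$,
while all degrees occurring in $f\circ h$ are. So $f=H_d$. The map which $f$
induces on $L$ has a Latt\`es iterate, and thus is a Latt\`es map. This
completes the proof of Theorem 3.

\end{document}
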